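\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Rth}{\mathbf{R}^3}
\newcommand{\Hth}{\mathbf{H}^3}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Triple and Quadruple Bubbles in $\Hth$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section*{Abstract}
We prove the multi-bubble conjecture in hyperbolic three-space $\Hth$, including uniqueness, for
\begin{itemize}
\item four regions, when one volume is at most an absolute constant $\varepsilon_0$ and the other three are arbitrary;
\item three regions of arbitrary volumes.
\end{itemize}
Hyperbolic area is an average of Euclidean areas. Through Huygens' principle, this reduces the problem to the nonnegativity of a function of the first moments of the regions. The case of four volumes all larger than $\varepsilon_0$ remains open.

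\section{Introduction}

\subsection{The multi-bubble conjecture in $\Hth$}

In 2002 Hutchings, Morgan, Ritor\'e, and Ros \cite{HMRR} proved the double bubble conjecture in $\Rth$. In $\Hth$, Cotton and Freeman \cite{CF} settled the case of equal volumes, and Corneli et al.\ \cite{C} the case where the smaller volume is at least $85\%$ of the larger. Sullivan's conjecture \cite{SM} predicts more generally that the least-area way to enclose and separate $k\le n+1$ volumes in $\R^n$ is a standard cluster, and the same is expected in $\mathbf S^n$ and $\mathbf H^n$. After the work of Milman and Neeman \cite{MN}, the Euclidean and spherical conjectures were recently proved by Wang \cite{W3} and by Lu, Wang, Xia, and Zhang \cite{LWXZ}. In hyperbolic space, Milman and Xu \cite{MX} showed that standard clusters are stable, and Wang proved the double bubble conjecture in $\mathbf H^n$ \cite{W1} and the triple bubble conjecture in $\mathbf H^2$ \cite{W2}. We have found no minimality theorem in the literature for three or more bubbles in $\Hth$.

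Our Main Theorem (Theorem \ref{main4}) says that an area-minimizing quadruple bubble in $\Hth$ is standard as soon as one of its four volumes is at most an absolute constant $\varepsilon_0$. Nothing is assumed about the sizes or ratios of the other three. The proof also gives the triple bubble theorem for all volumes (Theorem \ref{main3}). This falls short of the full conjecture: we do not treat four volumes that all exceed $\varepsilon_0$, nor higher dimensions, and we do not compute $\varepsilon_0$.

\smallskip\noindent{\bf The proof.}
Each point $\omega$ of the sphere at infinity gives a half-space model, in which a cluster $\Omega$ has a Euclidean perimeter $P_\omega$ and Euclidean volumes $V_\omega$. The hyperbolic perimeter is the average of $P_\omega$. By the Euclidean theorem it is therefore enough to prove
\begin{equation}\label{goal}
\frac1{4\pi}\int_{\mathbf S^2}I_E(V_\omega)\,d\omega\ \ge\ I(v),
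\end{equation}
where $v$ is the vector of hyperbolic volumes, and $I_E$ and $I$ are the perimeters of standard clusters in $\Rth$ and $\Hth$. Section \ref{sec:wave} joins the two sides of \eqref{goal} along a light cone in the space of constant curvature metrics. Their difference is an integral of a ``moment function'' $M$ (Definition \ref{defM}), evaluated on shrunken M\"obius images of $\Omega$.

The main difficulty is to show that $M\ge0$. On the sphere, the analogous inequality follows from concavity along a segment of positive semidefinite Gram matrices. Here the Gram matrices are Lorentzian, and a segment between two of them can contain matrices that describe no cluster. For three bubbles, a bending argument and a maximum principle on the adjacency graph produce a segment that avoids this (Section \ref{sec:three}). For four bubbles, the three-bubble estimate forces a small bubble to sit where all the other regions nearly meet, and then a second kind of segment is available (Section \ref{sec:four}).

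\subsection{Sources of the ideas}
The description of clusters by affine functions is that of \cite{MN}. On the sphere, the use of a first-moment inequality, its proof by concavity in a Gram matrix, and its link to a differential inequality in the conformal parameters are due to \cite{W3,LWXZ}. Proposition \ref{concavity} adapts Wang's argument \cite[\S3]{W3}, which combines a convexity inequality on each wall with the removal of fluxes by rotations. Letting surface tensions vary goes back to Lawlor \cite{La}. Lemma \ref{formulas} is a relative of Csik\'os's variation formula, and the passage to two extra dimensions is used as in Bezdek and Connelly \cite{BC}. Proposition \ref{kirchhoff} is a form of Kirchhoff's formula.

\section{The moment function in $\Hth$}

\subsection{Voronoi configurations}

Give $\R^{3,1}$ the form $\ip xy=x'\cdot y'-x^0y^0$. Put $q(x)=-1-\ip xx$ and $K=\{q\ge0,\ x^0>0\}$. Then $K$ is convex and $\partial K=\Hth$, with volume element $dp=\delta(q/2)\,dx$ and $\cosh d(p,\tilde p)=-\ip p{\tilde p}$. Let $\R^{4,1}=\R^{3,1}\oplus\R$, with the unit spacelike vector $\theta=(0,1)$ and closed future cone $\mathcal C$. Thus $x\in K$ if and only if $(x,1)\in\mathcal C$.

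Let $k\le4$. A \emph{configuration} consists of future timelike vectors $c_1,\dots,c_k\in\R^{3,1}$ and real numbers $\lambda_1,\dots,\lambda_k$. The exterior has the label $0$, with $c_0=0$ and $\lambda_0=0$. Put
\[
C_i=(c_i,\lambda_i),\qquad f_i(x)=\ip{c_i}x+\lambda_i,\qquad K_i=\{x\in K: f_i(x)=\max_jf_j(x)\}.
\]
The cells $K_i$ are convex, and compact for $i\ge1$. Double subscripts on $c,\lambda,C,f$ denote differences, so $c_{ij}=c_i-c_j$. Define the $k\times k$ Gram matrices and the squared tensions
\[
S=(\ip{c_i}{c_j}),\qquad G=(\ip{C_i}{C_j})=S+\lambda\lambda^T,\qquad \sigma_{ij}^2=\ip{C_{ij}}{C_{ij}} .
\]
The pair $(S,\lambda)$, or $(G,\lambda)$, determines the configuration up to isometry. A symmetric matrix occurs as $S$ exactly when its entries are negative and it has only one negative eigenvalue.

A configuration is \emph{nondegenerate} if $S$ is invertible, that is, if $c_1,\dots,c_k$ are independent. It is \emph{full} if each $f_i$ is the unique largest function somewhere in $K$. In a full configuration no three $C_i$ are collinear. Also $\sigma_{ij}>0$, since $f_{ij}$ changes sign on $K$; and $\sigma_{ij}$ is the length of the gradient of $f_{ij}|_{\Hth}$ on its zero set.

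Let $d\mu_{ij}=\delta(f_{ij})\,dx$ on the \emph{wall} $K_i\cap K_j$, and let $\Sigma_{ij}=K_i\cap K_j\cap\Hth$. Put
\begin{gather*}
V_i=\int_{K_i\cap\Hth}dp,\qquad b_i=\int_{K_i\cap\Hth}p\,dp,\qquad W_i=\int_{K_i}dx\qquad(i\ge1),\\
w_{ij}=\int d\mu_{ij},\qquad \Phi=\int_{\Hth}\max_jf_j\,dp .
\end{gather*}
Let $L$ be the Laplacian with weights $w_{ij}$. This is the $k\times k$ matrix with $y^TLy=\sum_{0\le i<j}w_{ij}(y_i-y_j)^2$, where $y_0=0$. Then $\tr(LG)=\sum_{i<j}w_{ij}\sigma_{ij}^2$. In a full configuration the graph of pairs with $w_{ij}>0$ is connected, so every Laplacian with positive weights on these pairs is positive definite.

\subsection{Volume and variation formulas}
A dot denotes the derivative along a $C^1$ path of configurations.

\begin{lem}\label{formulas}
For a full or nondegenerate configuration,
\begin{gather}
b=Lc,\qquad V=L\lambda-4W,\qquad \Phi=\tr(LG)-4\lambda\cdot W,\label{bLc}\\
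\dot\Phi=\tfrac12\tr(L\dot G)-4W\cdot\dot\lambda .\label{dPhi}
\end{gather}
Near a full configuration $V,b,W$ are $C^1$, and
\begin{equation}\label{second}
\dot W_i=\sum_j\int\dot f_{ij}\,d\mu_{ij},\qquad
\sum_i\ip{\dot c_i}{\dot b_i}+\dot\lambda\cdot\dot V=\sum_{i<j}\int_{\Sigma_{ij}}\dot f_{ij}^{\,2}\,\delta(f_{ij})\,dp .
\end{equation}
For arbitrary configurations with the same $\lambda$, $S\le\tilde S$ implies $\Phi(S,\lambda)\le\Phi(\tilde S,\lambda)$.
\end{lem}

\begin{proof}
Let $\chi_i$ be the indicator of the polyhedron where $f_i$ is largest. Its gradient is $c_{ij}\delta(f_{ij})$ on the face shared with $j$, and $\nabla 1_K=-x\,\delta(q/2)$. Integration by parts gives
\[
b_i=\int_K\nabla\chi_i=\sum_jw_{ij}c_{ij},\qquad V_i=-\int_K\operatorname{div}(\chi_ix)=\sum_jw_{ij}\lambda_{ij}-4W_i .
\]
Substitute these in $\Phi=\sum\ip{c_i}{b_i}+\lambda\cdot V$ and $\dot\Phi=\sum\ip{\dot c_i}{b_i}+\dot\lambda\cdot V$ to get the rest of \eqref{bLc} and \eqref{dPhi}. Formula \eqref{second} is differentiation of integrals over moving domains: the walls cross $\Hth$ transversally, and their boundaries are null in the walls and in the $\Sigma_{ij}$.

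For the last assertion, add a small multiple of the identity to $S$ and $\tilde S$. The segment between them is then nondegenerate except at finitely many points. Apply \eqref{dPhi} and the continuity of $\Phi$.
\end{proof}

\begin{lem}\label{pressure}
At a full nondegenerate configuration, with $G$ held fixed, $\partial V/\partial\lambda=-3L$ and $\partial W/\partial\lambda=-L^\sharp$. Here $L^\sharp$ is the Laplacian with weights $\frac52\int q\,d\mu_{ij}$.
\end{lem}

\begin{proof}
Choose $o\in\R^{3,1}$ where all the $f_i$ vanish, and put $\dot c_i=\dot\lambda_io$. Then $\dot G=0$ and $\dot f_{ij}=\dot\lambda_{ij}(1+\ip ox)$. The field $x-o$ is tangent to each wall and to its flat faces, and has divergence $3$ there. The divergence theorem for $x-o$ and for $\frac q2(x-o)$ gives
\[
\int_{\Sigma_{ij}}(1+\ip op)\,\delta(f_{ij})\,dp=-3w_{ij},\qquad \int(1+\ip ox)\,d\mu_{ij}=-\frac52\int q\,d\mu_{ij}.\qedhere
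\]
\end{proof}

\begin{lem}\label{definite}
\textup{(a)} If $S'>0$ and $\tau_i>\sqrt{S'_{ii}}$, then $S=S'-\tau\tau^T$ is the matrix of a nondegenerate configuration, and some $u\in\operatorname{int}K$ satisfies $\ip{c_i}u=-\tau_i$ for all $i$.

\textup{(b)} Fix $G>0$. Every $\lambda$ with $\lambda_i>\sigma_{0i}$ gives a full nondegenerate configuration with all $w_{ij}>0$. The maps $\lambda\mapsto V$ and $\lambda\mapsto W$ are diffeomorphisms onto $(0,\infty)^k$.
\end{lem}

\begin{proof}
(a) The entries of $S$ are negative, and $a=\tau^TS'^{-1}\tau>1$, so $S$ has signature $(k-1,1)$. The solution $u$ in the span of the $c_i$ has $\ip uu=\tau^TS^{-1}\tau=a/(1-a)<-1$. It is future pointing because $\tau_i>0$.

(b) By (a), the $f_i$ all vanish at a point $o\in\operatorname{int}K$, and the cells are cones with apex $o$, cut off by $K$. So all $W_i$ and $w_{ij}$ are positive. For $i\ge1$, a ray from $o$ inside the $i$th cone leaves $K$, so $V_i>0$. By Lemma \ref{pressure}, both maps are local diffeomorphisms. Now
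\begin{equation}\label{caps}
K_i\subset\{x\in K:f_i\ge0\}\subset K_1\cup\dots\cup K_k ,
\end{equation}
and the volume of the middle set, in $K$ or on $\Hth$, is a function of $\lambda_i/\sigma_{0i}\in(1,\infty)$ that decreases from $\infty$ to $0$. Hence both maps are proper, and so are diffeomorphisms.
\end{proof}

\subsection{Standard clusters and the moment function}

A \emph{cluster} is a family $\Omega=(\Omega_1,\dots,\Omega_k)$ of disjoint sets of finite perimeter and positive finite volume. Its perimeter $P(\Omega)$ is the total area of its interfaces. A cluster in $\Hth$ is \emph{standard} if, in a conformal model, it is a bounded M\"obius image of the Voronoi partition of $\mathbf S^3$ by $k+1$ equidistant points. The map $p\mapsto(p,1)$ embeds $\Hth$ conformally in the sphere of null rays, on which the M\"obius maps act by Lorentz transformations. So the standard clusters are the clusters $(K_i\cap\Hth)_{i\ge1}$ of the configurations with all $\sigma_{ij}=1$ and all $\lambda_i>1$. We write $G^*$ for their Gram matrix, which has diagonal entries $1$ and other entries $\frac12$. Note that $G^*\ge\frac12\,\mathrm{Id}$.

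By Lemma \ref{definite}, each $v\in(0,\infty)^k$ is the volume vector of a standard cluster $\Omega^*$, unique up to isometry. A star marks the quantities belonging to it. Put $I(v)=P(\Omega^*)$. The interfaces meet at $120^\circ$ and have mean curvatures $2\lambda^*_{ij}$, so the first variation formula and Lemma \ref{pressure} give
\begin{equation}\label{hessI}
\nabla I=2\lambda^*,\qquad \nabla^2I=-\tfrac23(L^*)^{-1}.
\end{equation}

\begin{defn}\label{defM}
Let $\Omega_1,\dots,\Omega_k\subset\Hth$ be disjoint bounded sets with positive volumes $v$ and moments $b_i=\int_{\Omega_i}p\,dp$. Put
\[
E(\Omega)=-\sum_{i,j}(L^*)^{-1}_{ij}\ip{b_i}{b_j}=\sum_{i,j}(L^*)^{-1}_{ij}\int_{\Omega_i}\!\int_{\Omega_j}\cosh d .
\]
The \emph{moment function} is $M(\Omega)=E(\Omega)-E(\Omega^*)$.
\end{defn}

\subsection{Concavity}

\begin{prop}\label{concavity}
Suppose a path passes through a full nondegenerate configuration with $\dot W=0$ there. Then at that point
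\[
\tfrac12\tr(\dot L\dot G)\le-\sum_{i<j}w_{ij}\dot\sigma_{ij}^2 .
\]
\end{prop}

\begin{proof}
Since $b=Lc$ and $S$ is invertible, $L$ is $C^1$. Differentiating \eqref{bLc} and using \eqref{second} gives
\begin{equation}\label{wallsum}
\tfrac12\tr(\dot L\dot G)=\sum_{i<j}\Big(\int_{\Sigma_{ij}}\dot f_{ij}^{\,2}\,\delta(f_{ij})\,dp-w_{ij}\ip{\dot C_{ij}}{\dot C_{ij}}\Big).
\end{equation}

\emph{Removing the fluxes.} The fluxes $F_{ij}=\int\dot f_{ij}\,d\mu_{ij}$ form a circulation on the graph of pairs with $w_{ij}>0$, because $\dot W=0$. Adding an infinitesimal isometry $Rc_i$ to every $\dot c_i$ changes neither side of the desired inequality. We claim that $R$ can be chosen to make every $F_{ij}$ vanish.

The vector $Rc_{ij}$ is tangent to the wall and $x=-\nabla(q/2)$. Integrating by parts, the flux produced by $R$ is
\[
F^R_{ij}=\sum_mJ_{ijm}\,(d\eta)_{ijm},\qquad \eta_{ij}=\ip{Rc_i}{c_j},\qquad(d\eta)_{ijm}=\eta_{ij}+\eta_{jm}+\eta_{mi}.
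\]
Here $J_{ijm}\ge0$ is the integral of $\frac q2\,\delta(f_{ij})\delta(f_{im})$ over $K_i\cap K_j\cap K_m$, and is symmetric in its indices. Each $F^R$ is a circulation. Suppose an antisymmetric $g_{ij}$ annihilates every $F^R$. After subtracting a gradient we may assume $g_{0j}=0$. The $c_i$ are independent, so some $R$ has $\eta=g$. Then $\sum J_{ijm}(dg)_{ijm}^2=0$, and $dg$ vanishes at every triple junction inside $K$. A generic contraction of a loop in the convex set $K$ meets only walls and triple junctions. Hence $g$ is a gradient on the graph, and annihilates every circulation. So the $F^R$ exhaust the circulations, which proves the claim.

\emph{One wall.} Assume now that $F_{ij}=0$ and $w_{ij}>0$. Let $Y$ be the projection of $\dot C_{ij}$ to $C_{ij}^\perp$, so that $\ip YY=\ip{\dot C_{ij}}{\dot C_{ij}}-\dot\sigma_{ij}^2$. Let $\mathcal W\subset C_{ij}^\perp$ be the convex polyhedral cone where $\ip{C_i}X$ is the largest of the $\ip{C_l}X$. Put $Q(X)=-\ip XX\,1_{\mathcal C}(X)$ and
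\[
\zeta(t)=\int_{\mathcal W}Q(X+tY)\,e^{-\ip X\theta}\,\delta(\ip{C_{ij}}X)\,dX .
\]
The integral converges because the wall is compact. Since $\sqrt Q$ is concave on $\mathcal C$, the integrand is log-concave in $(X,t)$. By Pr\'ekopa's theorem that marginals of log-concave functions are log-concave \cite{Pr}, so is $\zeta$. Differentiating, and writing $X=s(x,1)$, we find
\[
\zeta'(0)=-48F_{ij}=0,\qquad \zeta''(0)=12\Big(\int_{\Sigma_{ij}}\dot f_{ij}^{\,2}\,\delta(f_{ij})\,dp-w_{ij}\ip YY\Big).
\]
Thus $\zeta''(0)\le0$, and the $ij$ term of \eqref{wallsum} is at most $-w_{ij}\dot\sigma_{ij}^2$. Terms with $w_{ij}=0$ vanish.
\end{proof}

\section{Nonnegativity of the moment function for three volumes}\label{sec:three}

\subsection{Introduction}
Throughout this section $k\le3$. For a full configuration put
\[
A=\tr(LG)=\Phi+4\lambda\cdot W .
\]
Fix a standard configuration, and let $w^*_{\min}$ be the least of its weights $w_{ij}^*$. We will deduce $M\ge0$ from the following finite-dimensional inequality.

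\begin{prop}\label{tangent}
Every full configuration with $W=W^*$ satisfies
\[
D:=\tr\big(L^*(G+G^*)\big)-2A\ \ge\ \frac{w^*_{\min}}{50}\,\big(\max\sigma_{ij}^2-2\big)_+ .
\]
\end{prop}

The proof uses three lemmas. Lemma \ref{bending} bends the configuration until every two cells meet. Lemma \ref{types} shows that two types then remain. Lemma \ref{path} joins each type to the standard configuration along a segment of Gram matrices.

\subsection{Bending}

\begin{lem}\label{bending}
Given a full configuration, there is another in which every two cells $K_i,K_j$ meet, which has the same $\lambda$, $W$, and $w$, and whose tensions are no larger, and are unchanged where $w_{ij}>0$. In particular it has the same $A$.
\end{lem}

\begin{proof}
Consider all full configurations with these properties except that of meeting. We first check that $\sum\sigma_{ij}^2$ attains its minimum among them. In a minimizing sequence $S$ is bounded, and by \eqref{caps} its diagonal stays away from $0$. So after isometries a subsequence converges to a configuration. Suppose several $f_i$ coincide in the limit. Take a large compact convex subset of their common cell, on which the other functions are strictly smaller. Late in the sequence it is divided among at least two of these labels, so two of them have $w_{ij}>0$. But then $\sigma_{ij}$ is a fixed positive number, a contradiction. Hence the limit is full and is a minimizer.

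Suppose two cells of the minimizer are disjoint. We claim that there are numbers $\varphi_l=\ip{c_l}z+\text{const}$, of both signs, such that cells with $\varphi_l\varphi_m<0$ are disjoint. This is clear if $c_0,\dots,c_k$ are affinely independent. Otherwise these distinct points lie in a plane, and there are three cases.
\begin{enumerate}
\item Some $c_j$ lies between $c_a$ and $c_b$. Then $f_j$ exceeds a convex combination of $f_a$ and $f_b$ by a positive constant, so $K_a\cap K_b=\emptyset$. If all the points are collinear, let $\varphi$ vanish at $c_j$ only. If not, let it vanish on the line through $c_j$ and the fourth point.
\item The points form a convex quadrilateral with diagonals $ab$ and $lm$. A convex combination of $f_a,f_b$ differs by a constant from one of $f_l,f_m$. If both $K_a\cap K_b$ and $K_l\cap K_m$ were nonempty, the constant would be $0$ and all four cells would meet. So, say, $K_a\cap K_b=\emptyset$. Let $\varphi$ vanish on the line through $c_l$ and $c_m$.
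\item The point $c_j$ is interior to the triangle $c_ac_bc_l$. If, say, $K_a\cap K_b=\emptyset$, let $\varphi$ vanish on the line through $c_j$ and $c_l$. Otherwise choose a point on each of the three outer walls. By the Knaster--Kuratowski--Mazurkiewicz lemma, the triangle they span contains a point where $f_a=f_b=f_l$, and there $f_j$ is larger. The segments from this point to the three chosen points show that $K_j$ meets the other three cells. Then all cells meet in pairs, a contradiction.
\end{enumerate}
This proves the claim. We may take $z$ in the span of the $c_l$.

Let $e$ be a unit vector orthogonal to this span. For small $t\ge0$, let $T_t$ be a linear map of the span, close to the identity, with $\ip{T_tx}{T_ty}=\ip xy-t\ip xz\ip yz$. Put
\[
c_l(t)=T_tc_l+\sqrt t\,(|\varphi_l|-|\varphi_0|)\,e .
\]
This lowers $\sigma_{lm}^2$ by $4t|\varphi_l\varphi_m|$ when $\varphi_l\varphi_m<0$, and leaves the other tensions unchanged. Let $\Phi^\sharp=\int_K\max f_j\,dx$. At fixed $\lambda$, integration by parts as in Lemma \ref{formulas} gives
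\[
\dot\Phi^\sharp=\frac14\sum_{l<m}\frac{d\sigma_{lm}^2}{dt}\int q\,d\mu_{lm}.
\]
Disjoint cells remain disjoint under small changes. So $\Phi^\sharp$ is independent of $t$, for small $t$ and all nearby $\lambda$. Its gradient and Hessian in $\lambda$ are $W$ and $L$, so these are independent of $t$ as well. This contradicts minimality.
\end{proof}

\subsection{Rings}

Suppose the $C_l$, for $l$ in some set of labels, are affinely independent, and their differences span a Lorentzian subspace $\mathcal E\subset\R^{4,1}$. Define $p_l\in\mathcal E$ by
\[
\ip{p_l}{C_{mn}}=\delta_{ln}-\delta_{lm}.
\]
Then $\sum p_l=0$. For labels $a,b$ in the set and $x\in K_a\cap K_b$, the projection of $(x,1)$ to $\mathcal E$ is
\begin{equation}\label{proj}
\sum_{l\ne a,b}f_{al}(x)\,p_l,\qquad\text{where } f_{al}(x)\ge0 .
\end{equation}
This projection is nonzero and future causal, since $\mathcal E^\perp$ is spacelike.

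Call a configuration a \emph{ring} if $k=3$, $G$ has signature $(2,1)$, every three $C_l$ span a spacelike plane, and exactly three of the four vectors $p_l$ are future pointing. The $p_l$ of a ring are timelike.

\begin{lem}\label{types}
Suppose every two cells of a full configuration meet. For small $\epsilon>0$, the configuration $(S+\epsilon G^*,\lambda)$ is full and nondegenerate, and either has $G>0$ or is a ring.
\end{lem}

\begin{proof}
Fullness and nondegeneracy are clear, and so is the case $G\ge0$. If three $C_l$ spanned a Lorentzian plane, \eqref{proj} would make all three of their $p_l$ future causal, contradicting $\sum p_l=0$. So every three $C_l$ span a positive semidefinite plane or line. If $G\not\ge0$, it follows that $k=3$, that $G$ has signature $(2,1)$, and that the four $p_l$ are nonzero causal vectors. By \eqref{proj}, no two of them are past pointing. As their sum is zero, exactly one is. Adding $\epsilon G^*$ makes the four planes spacelike and preserves these orientations.
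\end{proof}

\begin{lem}\label{path}
Suppose a full nondegenerate configuration has $G>0$ or is a ring. Then it starts a $C^1$ path of full nondegenerate configurations with constant $W$ and with Gram matrices $G_t=(1-t)G+tG^*$, $0\le t\le1$.
\end{lem}

\begin{proof}
For $G>0$ this follows from Lemma \ref{definite}. For a ring, $G_t$ is Lorentzian before some time $t_0<1$, semidefinite of rank two at $t_0$, and positive definite afterwards. By Lemma \ref{pressure}, $\lambda_t$ can be continued as long as the configuration stays nondegenerate. By \eqref{caps}, the ratios $\lambda_i/\sigma_{0i}$ stay in a compact subset of $(1,\infty)$. The tensions stay positive, so any limit configuration is full and has the same $W$. We must show that such a limit is nondegenerate.

\emph{Before $t_0$.} The four planes stay spacelike, so by continuity the configuration remains a ring. Let
\[
h=\lambda^TG_t^{-1}\lambda,\qquad \det S=(1-h)\det G_t .
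\]
This $h$ is the squared length of the projection of $\theta$ to $\mathcal E$, so initially $h<1$. It suffices to show that $\dot h\le0$.

Put $y=G_t^{-1}\lambda$ and $y_0=-\sum_{i\ge1}y_i$. The projection of $\theta$ is $\sum y_lC_l$, so $y_m=-\ip\theta{p_m}$. Suppose $p_m=(x,s)$ is future pointing. Among the labels other than $m$ there is an $i\ge1$, and $\ip{C_i}{p_m}\ge\ip{C_0}{p_m}=0$. Since $\ip{c_i}x<0$ and $\lambda_i>0$, we get $s>0$, and so $y_m<0$.

Let $\psi=(L^\sharp)^{-1}y$ and $\psi_0=0$. At every label, including $0$, the graph Laplacian of $\psi$ equals $y$. So $\psi$ has no maximum at any of the three labels with $p_m$ future pointing. List the labels as $l_0,l_1,l_2,l_3$ in order of decreasing $\psi$. Then $p_{l_1},p_{l_2},p_{l_3}$ are future timelike. Consider the variation
\[
\dot C_l=Z_l-Z_0,\qquad Z_{l_r}=\sum_{n>r}p_{l_n}.
\]
For $r<r'$, the difference $Z_{l_r}-Z_{l_{r'}}=\sum_{r<n\le r'}p_{l_n}$ is future timelike, and its product with $C_{l_r}-C_{l_{r'}}$ is $1$. Hence this variation has $\dot G=2G^*$, and $\dot f_{l_r}-\dot f_{l_{r'}}<0$ on $K$. If $\dot W^Z$ is the resulting change in $W$, then \eqref{second} gives
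\[
\psi\cdot\dot W^Z=\sum_{r<r'}(\psi_{l_r}-\psi_{l_{r'}})\int(\dot f_{l_r}-\dot f_{l_{r'}})\,d\mu_{l_rl_{r'}}\le0 .
\]
The variation preserves $\mathcal E$, and hence $h$. To restore $W$ at fixed $G$ we add $(L^\sharp)^{-1}\dot W^Z$ to $\dot\lambda$. This changes $\dot h$ by $2\psi\cdot\dot W^Z\le0$. Finally, scaling all the $C_l$ changes neither $W$ nor $h$. Since $(1-t)\dot G_t=G^*-G_t$, we conclude that $\dot h\le0$ along the path.

\emph{At $t_0$.} Let $\xi$ span the kernel of $G_{t_0}$, with $\xi_0=-\sum_{i\ge1}\xi_i$. If $\lambda\cdot\xi\ne0$, then $S=G_{t_0}-\lambda\lambda^T$ is invertible. If $\lambda\cdot\xi=0$, then $S\xi=0$, and so $\sum\xi_lC_l=0$. In a ring, a future timelike vector $X=\sum\xi'_lC_l$ with $\sum\xi'_l=0$ has three positive coefficients $\xi'_m=-\ip X{p_m}$. Up to sign, $\xi$ is a limit of such $\xi'$. So one $C_j$ is a convex combination of the others, which contradicts fullness.

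After $t_0$, Lemma \ref{definite} applies.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Proposition \ref{tangent}]
Along a path of full nondegenerate configurations with constant $W$, formula \eqref{dPhi} gives $\dot A=\frac12\tr(L\dot G)$. By Proposition \ref{concavity},
\begin{equation}\label{Add}
\ddot A\le\tfrac12\tr(L\ddot G)-\sum w_{ij}\dot\sigma_{ij}^2 .
\end{equation}
Let $\nu=\max|\sigma_{ij}^2-1|$. If $\nu\le\frac1{10}$, then $G>0$, and the same holds along the path to $G^*$ that is linear in the $\sigma_{ij}$. On that path the right side of \eqref{Add} is zero. Therefore $A\le\sum w^*_{ij}\sigma_{ij}$, that is,
\begin{equation}\label{near}
D\ge\sum w_{ij}^*(\sigma_{ij}-1)^2 .
\end{equation}

Next consider a configuration as in Lemma \ref{path}. Along its path, $D$ is convex by \eqref{Add}. At $t=1$ the configuration is the standard one by Lemma \ref{definite}, and $D$ vanishes to first order. So $D\ge0$. If $\nu\ge\frac1{10}$, apply \eqref{near} at the time when $\nu$ has dropped to $\frac1{10}$; convexity gives $D\ge w^*_{\min}\nu/50$.

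This proves the proposition for such configurations. It follows when every two cells meet by Lemma \ref{types} and continuity, since the standard configuration depends continuously on $W$. In general, apply Lemma \ref{bending}. Undoing the bending raises each $\sigma_{ij}^2$ by some $a_{ij}\ge0$, and raises $D$ by $\sum w_{ij}^*a_{ij}$.
\end{proof}

\begin{lem}\label{matching}
Let $c'_1,\dots,c'_k\in\Rth$ be distinct and nonzero, and let $\lambda,W^*\in(0,\infty)^k$. For some $\tau$, the configuration $c_i=(c_i',\tau_i)$, $\lambda$ is full and has $W=W^*$.
\end{lem}

\begin{proof}
On the set $\{\tau_i>|c_i'|\}$, the function $\int_K(\max f_j)\,dx/x^0+\tau\cdot W^*$ is convex, has gradient $W^*-W$, and tends to infinity with $\tau$. Near the boundary $\sum W_i$ is large by \eqref{caps}, so the function decreases in the direction $(1,\dots,1)$. It therefore has an interior minimum.
\end{proof}

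The link with the moment function is a completed square. Let $\tilde L>0$ be a matrix, let $b_i\in\R^{3,1}$ and $v_i\in\R$, and put $\hat c=\tilde L^{-1}b$. For any configuration, set
\[
\mathcal R=\Phi-\sum\ip{c_i}{b_i}-\lambda\cdot v .
\]
Then
\begin{equation}\label{square}
\begin{split}
-\sum\tilde L^{-1}_{ij}\ip{b_i}{b_j}={}&2\mathcal R+2\lambda\cdot v-2\Phi+\tr(\tilde LS)\\
&-\sum\tilde L_{ij}\ip{c_i-\hat c_i}{c_j-\hat c_j}.
\end{split}
\end{equation}
If $b$ and $v$ are the moments and volumes of disjoint sets $\Omega_i$, then $\mathcal R=\int\max f_j-\sum\int_{\Omega_i}f_i\ge0$.

\begin{thm}\label{M3}
If $k\le3$, then $M(\Omega)\ge0$.
\end{thm}

\begin{proof}
Take $\tilde L=L^*$ and $\lambda=\lambda^*$. Choose $c'$ arbitrarily close to the spatial part of $\hat c$, and $\tau$ by Lemma \ref{matching}. The last term of \eqref{square}, with its sign, is then nonnegative up to an arbitrarily small error. Subtract from \eqref{square} the same identity for $\Omega^*$ and $c=c^*$, in which $\mathcal R$ and the last term vanish. Up to the same error,
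\[
M(\Omega)\ge2\Phi^*-2\Phi+\tr\big(L^*(G-G^*)\big)=D\ge0 .\qedhere
\]
\end{proof}

\section{Nonnegativity of the moment function for four volumes}\label{sec:four}

\subsection{A criterion}

Let $k\le4$, and let $\hat c=(L^*)^{-1}b(\Omega)$, with Gram matrix $\hat S$. Thus $E(\Omega)=-\tr(L^*\hat S)$. The $\hat c_i$ are future timelike, because the inverse of a Laplacian has nonnegative entries.

\begin{prop}\label{criterion}
If $\sum_i(\ip{\hat c_i}u+\lambda_i^*)^2<\frac12$ for some future timelike $u$, then $M(\Omega)\ge0$.
\end{prop}

\begin{proof}
Put $\hat\tau_i=-\ip{\hat c_i}u$ and $\kappa=\lambda^*-\hat\tau$. On the hyperplane $\hat\tau^\perp$, the form $S^*$ equals $G^*-\kappa\kappa^T$, which is positive definite. After replacing $u$ by a large multiple, we may therefore assume that $u\in K$ and
\[
S_0'=S^*+\hat\tau\hat\tau^T>0 .
\]
By Lemma \ref{definite}(a), $\hat\tau_i=-\ip{c_i^*}{u^*}$ for some $u^*\in\operatorname{int}K$. Put
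\[
\beta=L^*\hat\tau,\qquad\text{so that}\qquad \beta_i=-\ip{b_i}u=-\ip{b^*_i}{u^*}>0 .
\]
Fix $\epsilon>0$. Let $S_1'=\hat S+\hat\tau\hat\tau^T+\epsilon\,\mathrm{Id}$, which is positive definite, and $S_t'=(1-t)S_0'+tS_1'$. For $\tau_i>\sqrt{(S'_t)_{ii}}$ and $\lambda\in\R^k$ define
\[
\Psi(t,\tau,\lambda)=2\Phi(S_t'-\tau\tau^T,\lambda)+2\beta\cdot\tau-2v\cdot\lambda-\tr(L^*S'_t),\qquad g(t)=\inf_{\tau,\lambda}\Psi .
\]

\emph{The endpoints.} Let $\bar c_i\in\R^{3,1}$ have Gram matrix $\bar S$, let $\bar u\in K$, and put $\bar\tau_i=-\ip{\bar c_i}{\bar u}$. Suppose $S'_t\ge\bar S+\bar\tau\bar\tau^T$. The vectors $\bar c_i+(\tau_i-\bar\tau_i)\bar u$ have Gram matrix at most $S'_t-\tau\tau^T$. So they are timelike, and they are future pointing by continuity from large $\tau_i$. By the monotonicity in Lemma \ref{formulas}, any disjoint sets with moments $\bar b$ and volumes $\bar v$ satisfy
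\begin{equation}\label{test}
\Phi(S'_t-\tau\tau^T,\lambda)\ge\sum\ip{\bar c_i+(\tau_i-\bar\tau_i)\bar u}{\bar b_i}+\lambda\cdot\bar v .
\end{equation}
Applying this to $(\hat c,u,\Omega)$ and to $(c^*,u^*,\Omega^*)$ gives
\[
g(1)\ge\beta\cdot\hat\tau-E(\Omega)-\epsilon\tr L^*,\qquad g(0)=\Psi(0,\hat\tau,\lambda^*)=\beta\cdot\hat\tau-E(\Omega^*).
\]
Also $\partial_t\Psi(0,\hat\tau,\lambda^*)=0$ by \eqref{dPhi}, so $g(t)\le g(0)+o(t)$. If $g$ is concave, then $g(1)\le g(0)$, and the proposition follows on letting $\epsilon\to0$.

\emph{The infimum is attained.} Apply \eqref{test} with $\bar c=0$ and with $\bar u$ the point of $\Hth$ proportional to $u^*$. Use sets obtained from $\Omega^*$ by slightly changing one volume, in either direction. Since $-\ip{b_i^*}{\bar u}<\beta_i$, we see that $\Psi\to\infty$ as $|\tau|+|\lambda|\to\infty$, uniformly in $t$.

Now take a sequence on which $\Psi$ is bounded, converging to $(t,\tau,\lambda)$, and suppose that $\tau_i=\sqrt{(S_t')_{ii}}$ for the labels $i$ in a nonempty set. For these labels $\lambda_i\le0$, since otherwise $\int(f_i)_+\to\infty$. Replace each such $\tau_i$ by $\tau_i+\delta$, and $\lambda_i$ by $\sqrt{2\tau_i\delta+\delta^2}$. Then $f_i\le0$ on $\Hth$, so these labels do not contribute to $\Phi$. The linear terms of $\Psi$ rise by $O(\delta)$ and fall by at least a positive multiple of $\sqrt\delta$. For small $\delta$ we obtain a value of $\Psi$ below the lower limit along the sequence. Hence the infimum is attained, and $g$ is lower semicontinuous.

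\emph{Concavity.} Let $(\tau,\lambda)$ attain $g(t)$, where $0<t<1$. The configuration is nondegenerate by Lemma \ref{definite}(a). It is full because $\partial_\lambda\Psi=0$ means $V=v$. For $\mu\in\R^k$, consider the line
\[
s\mapsto(t+s,\ \tau+s\mu,\ \lambda+s\mu),
\]
along which $G$ is affine in $s$. Let $u_t\in\operatorname{int}K$ satisfy $\ip{c_i}{u_t}=-\tau_i$. The contribution of $\mu$ to $\dot f_i$ can be realized as $\mu_i(1+\ip{u_t}x)$, and $1+\ip{u_t}x<0$ on $K$. So by \eqref{second}, $\mu$ acts on $\dot W$ as minus a positive definite Laplacian, and we can choose $\mu$ to make $\dot W=0$. Then \eqref{dPhi} and Proposition \ref{concavity} give $\ddot\Psi=\tr(\dot L\dot G)\le0$ at $s=0$.

Thus at each interior point, $g$ is touched from above by a function with nonpositive second derivative there. A lower semicontinuous function with this property is concave.
\end{proof}

\subsection{Estimates for small standard bubbles}

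We write $a\lesssim b$ if $a/b$ is bounded by an absolute constant.

\begin{lem}\label{estimates}
A standard configuration with $k\le4$ has the following properties.
\begin{enumerate}
\item[(a)] $w_{ij}\gtrsim\max(\lambda_i,\lambda_j)^{-4}$ for all $0\le i<j\le k$.
\item[(b)] Let $\lambda_j\ge2$ and $B_j=\{x\in K:f_j\ge0\}$. Then
\[
\int_{B_j}dx\lesssim\lambda_j^{-5},\qquad \int_{B_j}\delta(f_{lm})\,dx\lesssim\lambda_j^{-4}\quad(l\ne m),
\]
and $|f_l|\lesssim\lambda_j^{-1}$ on $B_j$ whenever $\lambda_l\le\lambda_j$. The sets $B_j\cap\Hth$ are balls of radius $\lesssim\lambda_j^{-1}$, any two of which meet.
\item[(c)] Let $k=4$ and $\Lambda=\max\lambda_i$. If $\min v_i\to0$, then $\Lambda\to\infty$. If $\lambda_j=\Lambda$ is large, then $v_j\gtrsim\Lambda^{-3}$.
\end{enumerate}
\end{lem}

\begin{proof}
Projection from $\mathbf H^5\subset\R^{3,1}\oplus\R^2$ onto $K$ carries volume to $2\pi\,dx$. Choose new coordinates in $\R^{5,1}$ whose origin in $\mathbf H^5$ lies over the apex $o$ of Lemma \ref{definite}. Then $c_i=(y_i,\lambda_i)$, where $y_1,\dots,y_k\in\R^5$ have Gram matrix $G^*$. The coordinate $z=p'/(p^0-1)$ ranges over $|z|>1$. In it,
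\[
ds=\frac{2|dz|}{|z|^2-1},\qquad f_i=\frac{2(y_i\cdot z-\lambda_i)}{|z|^2-1}.
\]
The measure $2\pi\,\delta(f_{ij})\,dx$ corresponds to $(2/(|z|^2-1))^4$ times Euclidean area on a hyperplane.

Let $m=\max(\lambda_i,\lambda_j)$. The $ij$ wall contains the points where $y_i\cdot z-\lambda_i=y_j\cdot z-\lambda_j\in[0,m]$ and $y_l\cdot z\in[-m,0]$ for the other $l\ge1$. These include a set of area $\gtrsim m^4$ on which $|z|\lesssim m$. This gives (a). On $B_j$ we have $|z|\ge\lambda_j$, which gives the estimates in (b). The balls $\{f_j\ge0\}$ in $\mathbf H^5$ have radius $\operatorname{arccoth}\lambda_j$, are centered on $\Hth$, and contain the origin. So their traces on $\Hth$ meet in pairs.

For (c), the configuration depends continuously on $\lambda\in[1,\Lambda]^4$ if we allow null $c_i$. Since $\lambda^T(G^*)^{-1}\lambda\ge\frac85$ there, the apex stays in $\operatorname{int}K$. As in Lemma \ref{definite}, each $f_i$ is then strictly largest somewhere on $\Hth$. By compactness the volumes are bounded below in terms of $\Lambda$. Finally, if $\lambda_j=\Lambda$, then $v_j\ge w_{0j}\Lambda-4W_j$ by \eqref{bLc}, and we apply (a) and (b).
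\end{proof}

\subsection{Conclusion}

\begin{thm}\label{M4}
There is $\varepsilon_0>0$ such that $M(\Omega)\ge0$ whenever $k=4$ and $\min v_i\le\varepsilon_0$.
\end{thm}

\begin{proof}
In this proof $\lambda$, $L$, and $w$ refer to $\Omega^*$. By Lemma \ref{estimates}(c), we may assume that $\Lambda=\lambda_4=\max\lambda_i$ is large. Suppose $M(\Omega)<0$. We will verify the hypothesis of Proposition \ref{criterion} at $u=b_4/v_4\in K$, which gives a contradiction. Choose coordinates with $u$ on the time axis.

\emph{Separating the scales.} One of the four intervals $[\Lambda^{1-(m+1)/100},\Lambda^{1-m/100})$, $0\le m\le3$, contains no $\lambda_i$. For that $m$ put $r=\Lambda^{-1+m/100}$, so that $\Lambda^{-1}\le r\le\Lambda^{-0.97}$. Let $T=\{j:\lambda_j\ge1/r\}$, which contains $4$, and let $B$ be the set of remaining labels $i\ge1$. If $B$ is empty, omit all the terms involving it.

Put
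\[
N=(L_{TT})^{-1},\quad \Pi=-NL_{TB},\quad \tilde L=L_{BB}+L_{BT}\Pi,\quad \tilde b=b_B+\Pi^Tb_T,\quad\tilde v=v_B+\Pi^Tv_T .
\]
Each row of $\Pi$, completed by an entry $\Pi_{j0}$, is a probability vector on $B\cup\{0\}$. The maximum principle and Lemma \ref{estimates} give, for $i,j\in T$ and $l\in B\cup\{0\}$,
\begin{equation}\label{Nbounds}
0\le N_{ij}\le\frac1{w_{0i}}\lesssim\lambda_i^4,\qquad N_{j4}\gtrsim r^{-4},\qquad \Pi_{4l}\ge\frac{w_{4l}}{L_{44}}\gtrsim1 .
\end{equation}
For the middle bound we used $N_{44}\ge1/L_{44}$ and, for $j\ne4$, $N_{j4}\ge w_{j4}/(L_{jj}L_{44})$. Block elimination gives $\hat c_B=\tilde L^{-1}\tilde b$ and
\begin{equation}\label{schur}
\begin{split}
E(\Omega)&=-\sum\tilde L^{-1}_{ij}\ip{\tilde b_i}{\tilde b_j}+\sum_{i,j\in T}N_{ij}(v_iv_j+d_{ij}),\\
d_{ij}&=\int_{\Omega_i}\!\int_{\Omega_j}(\cosh d-1).
\end{split}
\end{equation}

Deleting the labels in $T$ from $(c^*,\lambda)$ leaves a standard configuration with at most three bubbles. Call its Laplacian $L^B$. By Lemma \ref{estimates}(a), the weights of $L^B$ and of $\tilde L$ are $\gtrsim r^4\Lambda^{0.04}$. By (b), they differ from each other by $\lesssim r^4$, since both are that close to the corresponding $w_{ij}$.

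\emph{Comparing with $\Omega^*$.} By Lemma \ref{matching}, choose a configuration $(c,\lambda_B)$ on the labels $B$, with the same $W$ as $(c^*_B,\lambda_B)$, and with spatial part arbitrarily close to that of $\hat c_B$. Let $f_l$ be its functions, and let $\Delta$ be the time component of $c-\hat c_B$. Apply \eqref{square} to $\tilde L,\tilde b,\tilde v$. By Jensen's inequality and \eqref{Nbounds},
\[
\mathcal R\ge\int_{\Omega_4}\Big(\max_lf_l-\sum_l\Pi_{4l}f_l\Big)dp\ \gtrsim\ v_4\max_l|f_l(u)| .
\]

Apply \eqref{square} and \eqref{schur} also to $\Omega^*$, with $c=c_B^*$. The last term of \eqref{square} vanishes, and $\mathcal R^*$ is an integral over the bubbles labeled by $T$. So $\mathcal R^*\lesssim r^4$ by Lemma \ref{estimates}(b). Likewise, if $\lambda_i\le\lambda_j$ in $T$, then
\[
N_{ij}d^*_{ij}\lesssim\lambda_i^4\cdot\lambda_i^{-3}\lambda_j^{-3}\lambda_i^{-2}\le r^4 .
\]
Subtracting the identities for $\Omega$ and $\Omega^*$,
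\[
M(\Omega)\ge2\mathcal R+\Delta^T\tilde L\Delta+\sum N_{ij}d_{ij}+D+\tr\big((\tilde L-L^B)(G-G^*)\big)-O(r^4).
\]
Here $D$ is the quantity in Proposition \ref{tangent} for the labels $B$. The trace is $O(r^4)(1+\max\sigma_{ij}^2)$. For large $\Lambda$, that proposition shows that $D$ plus the trace is at least $-O(r^4)$. Since $M(\Omega)<0$, we obtain
\[
\max_l|f_l(u)|\lesssim r^4\Lambda^3,\qquad|\Delta|^2\lesssim\Lambda^{-0.04},\qquad d_{j4}\lesssim r^8\quad(j\in T).
\]

\emph{The criterion.} Put $\kappa_i=\ip{\hat c_i}u+\lambda_i$. We have $(u^0)^2=1+d_{44}/v_4^2=1+o(1)$ as $\Lambda\to\infty$. So for $l\in B$,
\[
\kappa_l=f_l(u)+u^0\Delta_l=o(1).
\]
The equations $L\hat c=b$ and $L\lambda=v+4W^*$, together with $\ip{b_j}u=-v_j-d_{j4}/v_4$, give
\[
\kappa_T=\Pi\kappa_B+N\big(4W^*_j-d_{j4}/v_4\big)_{j\in T}=o(1)+O(\Lambda^4r^5+\Lambda^7r^8)=o(1).
\]
All these bounds are uniform. Hence $|\kappa|^2<\frac12$ once $\Lambda$ exceeds an absolute constant, as required.
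\end{proof}

\section{The wave inequality}\label{sec:wave}

Let $\Omega$ be a bounded cluster with volumes $v$. For $\Theta\in\R^{4,1}$ put $\rho_\Theta(p)=\ip{(p,1)}\Theta$, and consider only those $\Theta$ for which $\rho_\Theta>0$ on the closure of the bubbles. Multiplying the hyperbolic metric by $\rho_\Theta^{-2}$ gives a metric of constant curvature $-\ip\Theta\Theta$. In it the cluster has volumes and perimeter
\[
V_i(\Theta)=\int_{\Omega_i}\rho_\Theta^{-3},\qquad P(\Theta)=\int_{\text{interfaces}}\rho_\Theta^{-2}.
\]
Since $(p,1)$ is null, both are annihilated by the wave operator $\Box=\partial_1^2+\partial_2^2+\partial_3^2-\partial_0^2+\partial_s^2$ of $\R^{4,1}$. If $\ip\Theta\Theta=1$, a Lorentz transformation taking $\Theta$ to $\theta$ carries $\Omega$ to a bounded cluster $\Omega_\Theta$ in $\Hth$ with volumes $V(\Theta)$. For spacelike $\Theta$ define
\[
U(\Theta)=\mathcal I\big(V(\Theta),\ip\Theta\Theta\big),\qquad\mathcal I(V,\gamma)=\gamma^{-1}I(\gamma^{3/2}V).
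\]
This is the perimeter of the standard cluster with the same volumes and curvature. It is $C^2$ and homogeneous of degree $-2$.

\begin{lem}\label{box}
If $\ip\Theta\Theta=1$, then $\Box U(\Theta)=6M(\Omega_\Theta)$. Moreover $I(v)=3E(\Omega^*)$.
\end{lem}

\begin{proof}
By Lorentz invariance we may take $\Theta=\theta$. On the hypersurface $\ip\Theta\Theta=1$, a function homogeneous of degree $a$ satisfies $\Box=\Box'+a(a+3)$, where $\Box'$ is the intrinsic wave operator. Thus $\Box'V=0$. The intrinsic gradient of $V_i$ at $\theta$ is $-3b_i$. By \eqref{hessI},
\[
\Box U=\Box'I(V)-2I(v)=6E(\Omega)-2I(v).
\]
For $\Omega=\Omega^*$ we have $U=P$, so the left side vanishes. Both assertions follow.
\end{proof}

Let $I_E(V)$ be the perimeter of the standard cluster in $\Rth$ with volumes $V$.

\begin{lem}\label{flat}
For $V$ in a compact subset of $(0,\infty)^k$ and small $\gamma>0$, the first derivatives of $\mathcal I$ are bounded, and $\mathcal I(V,\gamma)\to I_E(V)$ uniformly as $\gamma\to0$.
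\end{lem}

\begin{proof}
Consider the standard cluster with volumes $v=\gamma^{3/2}V$. By \eqref{caps}, each $\lambda^*_i$ is comparable to $\gamma^{-1/2}$. Since $f_i\le1/\lambda_i^*$, we get $\Phi^*=O(\gamma^2)$. Also $\Phi^*=\lambda^*\cdot v-E(\Omega^*)$. By \eqref{hessI} and Lemma \ref{box},
\[
\nabla_V\mathcal I=2\gamma^{1/2}\lambda^*,\qquad\partial_\gamma\mathcal I=\gamma^{-2}(3\lambda^*\cdot v-I)=3\gamma^{-2}\Phi^*,
\]
and both are bounded. Finally, a Euclidean standard cluster remains standard for the metric $(1-\gamma|x|^2/4)^{-2}|dx|^2$, and its volumes and perimeter change by $O(\gamma)$. This identifies the limit.
\end{proof}

For $\omega\in\mathbf S^2$, the function $p^0-p'\cdot\omega$ is the reciprocal of the height in a half-space model. So the Euclidean volumes and perimeter of $\Omega$ in that model are
\[
V_{\omega,i}=\int_{\Omega_i}(p^0-p'\cdot\omega)^{-3},\qquad P_\omega=\int_{\text{interfaces}}(p^0-p'\cdot\omega)^{-2}.
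\]

\begin{prop}\label{kirchhoff}
Let $\Theta(t,\omega)=(-t\omega,-t,1)$. Every bounded cluster with $k\le4$ satisfies
\[
\frac1{4\pi}\int_{\mathbf S^2}I_E(V_\omega)\,d\omega-I(v)=\lim_{t_1\to\infty}\frac3{2\pi}\int_0^{t_1}\!\int_{\mathbf S^2}t\,M(\Omega_{\Theta(t,\omega)})\,d\omega\,dt ,
\]
and the volumes of $\Omega_{\Theta(t,\omega)}$ are at most the corresponding volumes of $\Omega$.
\end{prop}

\begin{proof}
The vector $\Theta(t,\omega)$ is a unit spacelike vector, and $\rho_\Theta=1+t(p^0-p'\cdot\omega)\ge1$. This gives the second assertion. Put
\[
Z(r,\tau,s)=\frac r{4\pi}\int_{\mathbf S^2}U(-r\omega,-\tau,s)\,d\omega .
\]
Then $Z_{rr}-Z_{\tau\tau}+Z_{ss}$ is $r$ times the spherical mean of $\Box U$. Since $Z$ is homogeneous of degree $-1$, Euler's relation gives $Z_{ss}(t,t,1)=\frac{d^2}{dt^2}\big(t^2Z(t,t,1)\big)$. Hence the function
\[
m(t)=(Z_r-Z_\tau)(t,t,1)+\frac d{dt}\big(t^2Z(t,t,1)\big)
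\]
has $m'(t)$ equal to $t$ times the mean of $\Box U(\Theta(t,\cdot))$. Also $m(0)=U(\theta)=I(v)$. By homogeneity,
\[
m(t)=\big(Z-t^{-1}Z_s+t^{-2}(Z_r-Z_\tau)\big)(1,1,1/t).
\]
By Lemma \ref{flat}, this tends to the mean of $I_E(V_\omega)$ as $t\to\infty$. Now apply Lemma \ref{box}.
\end{proof}

\section{Triple and quadruple bubbles in $\Hth$}

Our main results combine Sections \ref{sec:three}--\ref{sec:wave} with two known facts.

\begin{prop}\label{existence}
For any prescribed positive volumes there is an area-minimizing cluster in $\Hth$, and every such cluster is bounded, up to null sets.
\end{prop}

\begin{proof}
See \cite[Theorem 2.3]{MN} and \cite[Chapter 13]{Mo}.
\end{proof}

\begin{prop}\label{euclid}
A cluster of $k\le4$ bubbles in $\Rth$ with volumes $V$ has perimeter at least $I_E(V)$, with equality only if it is standard up to null sets.
\end{prop}

\begin{proof}
See \cite[Theorem 1.1]{W3} or \cite[Theorem 1.1]{LWXZ}; for $k\le3$, see \cite{MN}.
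\end{proof}

\begin{thm}[Area-minimizing quadruple bubbles in $\Hth$]\label{main4}
There is an absolute constant $\varepsilon_0>0$ with the following property. If at least one of four positive volumes is at most $\varepsilon_0$, then the standard quadruple bubble is the least-area way to enclose and separate them in $\Hth$. It is the only minimizer, up to isometries and null sets.
\end{thm}

\begin{proof}
Take $\varepsilon_0$ from Theorem \ref{M4}. Let $\Omega$ be a minimizer; it is bounded by Proposition \ref{existence}. Every cluster $\Omega_{\Theta(t,\omega)}$ has a volume at most $\varepsilon_0$, so its moment function is nonnegative by Theorem \ref{M4}. Proposition \ref{kirchhoff} then gives \eqref{goal}.

At a point with $p^0=\cosh a$, the mean of $(p^0-p'\cdot\omega)^{-2}$ over $\mathbf S^2$ is
\[
\frac12\int_{-1}^1(\cosh a-y\sinh a)^{-2}\,dy=1 .
\]
So by Proposition \ref{euclid} and \eqref{goal},
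\[
P(\Omega)=\frac1{4\pi}\int_{\mathbf S^2}P_\omega\,d\omega\ \ge\ \frac1{4\pi}\int_{\mathbf S^2}I_E(V_\omega)\,d\omega\ \ge\ I(v).
\]
Since $\Omega$ is a minimizer, equality holds throughout, and $\Omega^*$ is a minimizer too. In particular $P_\omega=I_E(V_\omega)$ for some $\omega$. By Proposition \ref{euclid}, $\Omega$ is a Euclidean standard cluster in that half-space model. It is therefore standard in $\Hth$, and by Lemma \ref{definite} it is congruent to $\Omega^*$.
\end{proof}

\begin{thm}[Area-minimizing triple bubbles in $\Hth$]\label{main3}
The standard triple bubble is the least-area way to enclose and separate any three positive volumes in $\Hth$. It is the only minimizer, up to isometries and null sets.
\end{thm}

\begin{proof}
Repeat the preceding proof with Theorem \ref{M3} in place of Theorem \ref{M4}.
\end{proof}

\smallskip\noindent{\bf Future work.}
The conjecture in $\Hth$ would follow for all volumes from the finite-dimensional inequality $D\ge0$ of Proposition \ref{tangent} for $k=4$. The proof of Lemma \ref{path} does not extend to that case. With five labels, two of the vectors $p_l$ can be past pointing even though every two cells meet, and the variation used there no longer has a sign. In $\mathbf H^n$ with $n\ge4$ there is a second obstacle: the kernel that replaces the one in Proposition \ref{kirchhoff} is not a positive measure.

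\end{document}
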